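\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Isom}{Isom}

\title[Hyperbolic geometry is not locally extremal]{Hyperbolic Geometry is not Locally Extremal for Simplicial Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The simplicial volume of a closed hyperbolic $n$-manifold is its volume divided by the volume~$v_n$ of the regular ideal simplex. The sharp form of Gromov's conjecture on simplicial volume predicts that no larger ratio occurs under the hyperbolic lower bound for scalar or Ricci curvature. We show that for every $n\ge 6$ this fails arbitrarily close to hyperbolic geometry: there are closed manifolds with $\Ric=-(n-1)g$, with sectional curvature as close to~$-1$ as we like, and with $v_n\|M\|>\vol M$. The proof shows that Thurston's smearing cycle cannot be adapted to a small change of cone angle at quadratic cost.
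\end{abstract}
\maketitle

\section{Introduction}

The simplicial volume $\|M\|$ of an oriented closed connected manifold is the infimum of the $\ell^1$-norms of its real fundamental cycles. By the proportionality principle, the ratio $\|M\|/\vol M$ depends only on the Riemannian universal covering, and for hyperbolic $n$-manifolds it equals $1/v_n$ \cite{gromov,thurston}. Thurston's explanation is that the invariant measure on regular ideal simplices is a cycle. L\"oh proved that, in general, measure cycles compute the same seminorm as singular cycles~\cite{loeh}.

How large can the ratio be? Gromov's main inequality says that $\|M\|\le C_n\vol M$ whenever $\Ric\ge-(n-1)g$ \cite{gromov}. He conjectured the same bound under the hypothesis $\scal\ge -n(n-1)$, and a proof with a dimensional constant appeared recently~\cite{openai}. In the sharp form of the conjecture, which Gromov states with some reservation~\cite{four}, hyperbolic manifolds are extremal:
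\begin{equation}\label{sharp}
 v_n\|M\|\le\vol M .
\end{equation}
This is true for $n=2$ by Gauss--Bonnet and for $n=3$ by Perelman's work. Under the Ricci hypothesis it also holds for all metrics on a manifold that admits a hyperbolic metric~\cite{bcg}. One might therefore expect \eqref{sharp} at least for metrics that are almost hyperbolic. We prove the opposite.

\begin{theorem}\label{main}
Let $n\ge6$ and $\varepsilon>0$. There is an oriented closed connected Riemannian $n$-manifold $(M,g_E)$ with
\[ \Ric=-(n-1)g_E,\qquad |\sec+1|<\varepsilon,\qquad v_n\|M\|>\vol(M,g_E).\]
\end{theorem}

The examples are manifolds $M_{k,R}$ of Gromov--Thurston type~\cite{gt}. They carry a hyperbolic cone metric with angle $2\pi(1+\delta)$, $\delta=1/k$, along a totally geodesic submanifold~$B$ of codimension two that has an embedded tube of radius~$R$. For $R\ge R_0(k)$, the method of Fine--Premoselli~\cite{fp} and Hamenst\"adt--J\"ackel~\cite{hj} provides an Einstein metric~$g_E$ with $\sec=-1+O(\delta)$. Theorem~\ref{main} thus follows from a more precise statement.

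\begin{theorem}\label{excess}
Let $n\ge 6$ and $K>0$. For all sufficiently large~$k$ and all $R\ge R_0(k)$,
\[ v_n\|M_{k,R}\|\ \ge\ \vol(M_{k,R},g_E)+K\delta^2\vol B. \]
\end{theorem}

Our method does not decide the dimensions $4$ and~$5$, and it gives no explicit value of~$k$.

The proof has two parts. We turn a fundamental cycle into a measure~$\zeta$ on ideal simplices and let~$D$ be, roughly, its total squared deviation from regularity. The first part is the inequality
\[ v_n\|\zeta\|\ \ge\ \vol(M,g_E)+D/C-C\delta^2\vol B. \]
Its point is that no term of order~$\delta$ is left. Almost minimal cycles on hyperbolic manifolds equidistribute, as Jungreis showed~\cite{jungreis}; for the role of the dihedral angle see also~\cite{ffm}. We need a sharp rate, and we get it from the local spectral gap theorem of Boutonnet, Ioana and Salehi Golsefidy~\cite{bisg}.

The second part shows that $D/(\delta^2\vol B)$ cannot stay bounded. The simplices with a common ideal vertex form a measure cycle of almost equilateral Euclidean simplices on a horosphere. We prove that, to first order, such cycles cannot follow a conformal structure that is curved on large scales. The cone angle produces such curvature on every dyadic scale, and each scale contributes a fixed multiple of $\delta^2\vol B$ to~$D$.

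The manifolds are constructed in Section~\ref{manifolds}. In Section~\ref{cycles} we introduce measure cycles and expand a volume cocycle to first order. Section~\ref{equi} contains the first part of the proof and Section~\ref{proofsec} the second. Consequences are collected in Section~\ref{apps}. The Euclidean statement is proved in the Appendix.

Throughout, $n\ge6$ is fixed and $\delta$ is small. Constants, including those hidden in $\lesssim$ and $O(\cdot)$, depend only on~$n$ unless stated otherwise.

\section{Almost hyperbolic Einstein manifolds}\label{manifolds}

\subsection{Cone manifolds}

As in~\cite{hj}, we use subgroup separability to enlarge the tube while keeping the singular locus bounded.

\begin{lemma}\label{cone}
For all $k\ge3$ and $R>0$ there is an oriented closed connected manifold $M_{k,R}$ with a hyperbolic cone metric of angle $2\pi(k+1)/k$ along a non-empty totally geodesic submanifold~$B$ of codimension two, such that $B$ has an embedded $R$-tube with trivial normal holonomy. For fixed~$k$, the volume of~$B$ and the local geometry are bounded independently of~$R$.
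\end{lemma}

\begin{proof}
Gromov and Thurston construct a closed oriented arithmetic hyperbolic manifold~$W$ of simplest type with a dihedral symmetry group of order~$2k$ \cite{gt}, \cite[Section~2.2]{mst}. Its rotation~$\varrho$ fixes a submanifold~$B_0$ of codimension two, which bounds one half~$\Sigma^+$ of a mirror~$\Sigma_0$. The translates of~$\Sigma^+$ under~$\varrho$ cut~$W$ into $k$ wedges of angle~$2\pi/k$. Let $\Lambda$ be the orbifold group of $W/\langle\varrho\rangle$, and let $\psi\colon\Lambda\to\Z/k$ be the homomorphism with kernel~$\pi_1W$. Geometrically finite subgroups of~$\Lambda$ are separable~\cite{bhw}.

For each component $B_j$ of~$B_0$, choose a finite covering of~$\Sigma_0$ to which $B_j$ lifts with a very wide collar. Cut this covering along~$B_j$, and glue it to~$\Sigma^+$ along the copy of~$B_j$ that continues~$\Sigma^+$. A component with non-empty boundary of the result is a compact hyperbolic manifold~$\Sigma$ with a local isometry to~$\Sigma_0$. Its boundary injects into~$B_0$ and has a very wide collar, and near its boundary $\Sigma$ maps into~$\Sigma^+$.

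Let $\Lambda'\subset\Lambda$ be generated by $\pi_1\Sigma$ and the rotations about the boundary components of $\widetilde\Sigma\subset\HH^n$. The $\Lambda'$-translates of~$\widetilde\Sigma$ form a tree of convex pieces, meeting at angles at least $2\pi/k$ along axes that are far apart. Broken geodesics with long segments and angles at least $2\pi/k$ are uniform quasi-geodesics. Hence $\Lambda'$ is convex cocompact, $\Sigma$ embeds in $\Lambda'\backslash\HH^n$, and the singular locus of this orbifold is~$\partial\Sigma$, with an embedded $R$-tube. By separability, the $R$-neighbourhood of~$\Sigma$ embeds in a finite orbifold covering~$O$ of $W/\langle\varrho\rangle$.

Intersection with~$\Sigma$ defines $\phi\colon\pi_1^{\mathrm{orb}}(O\setminus\partial\Sigma)\to\Z$. With the appropriate coorientation, $\phi$ and~$\psi$ both send all meridians of~$\partial\Sigma$ to~$1$. The homomorphism $(\psi-\phi,\phi)$ to $\Z/k\times\Z/(k+1)$ is therefore injective on isotropy groups and maps the meridians to elements of order $k+1$. The completion of the corresponding covering is~$M_{k,R}$, and $\vol B\le k(k+1)\vol B_0$. The local geometry is bounded because $M_{k,R}$ is a branched covering of $W/\langle\varrho\rangle$ with bounded local degrees.
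\end{proof}

We write $M=M_{k,R}$, $\delta=1/k$ and $V=\vol B$. Fix a smooth function $\chi$ that is $0$ on $[0,1]$ and $1$ on $[2,\infty)$. We smooth the cone metric by replacing it in the tube with
\begin{equation}\label{model}
 g=dr^2+(1+\delta\chi(r))^2\sinh^2r\,d\theta^2+\cosh^2r\,g_B,\qquad\theta\in\R/2\pi\Z.
\end{equation}
Let $\cR$ be the difference between the curvature tensor of~$g$ and that of constant curvature~$-1$. It is supported in the $2$-neighbourhood~$N$ of~$B$, and it is $O(\delta)$ together with each of its derivatives. Put
\[ f=\Bigl(\frac{-\scal_g}{n(n-1)}\Bigr)^{n/2}. \]

\subsection{The Einstein metric}

\begin{lemma}\label{einstein}
For large~$k$ there is $R_0(k)\ge k$ such that, for $R\ge R_0(k)$, the manifold~$M$ has a metric $g_E$ with $\Ric=-(n-1)g_E$ and $\sec=-1+O(\delta)$, and
\[ \vol(M,g_E)=\int_Mf\,d\!\vol_g+O(\delta^2V). \]
\end{lemma}

\begin{proof}
We follow \cite{fp,hj}. The metrics $dt^2/P+P\,d\vartheta^2+t^2g_B$ with $P=t^2-1+at^{3-n}$ are Einstein \cite[Proposition~3.2]{fp}. They close up smoothly at the largest zero $t_a$ of~$P$ if $\vartheta$ has period $4\pi/P'(t_a)=2\pi(1+\frac{n-2}2a+O(a^2))$. Choose $a=O(\delta)$ such that this period is $2\pi(1+\delta)$. In a suitable radial coordinate, the metric then differs from~\eqref{model} by $O(\delta e^{-(n-1)r})$, with all derivatives. Cut off this difference in $R-1\le r\le R$. For fixed~$k$ the volume~$V$ is bounded, so the resulting metric~$g'$ satisfies $\Ric+(n-1)g'\to0$ in $C^1\cap L^2$ as $R\to\infty$.

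The linearised Einstein operator in Bianchi gauge is $L=\frac12\Delta_L+(n-1)$. For curvature close to~$-1$, Koiso's Bochner formula gives $\langle Lh,h\rangle\gtrsim\|h\|_{W^{1,2}}^2$ \cite{koiso}. By local elliptic estimates, $L^{-1}\colon C^{\alpha}\cap L^2\to C^{2,\alpha}\cap W^{2,2}$ is then bounded independently of~$R$. The inverse function theorem yields an Einstein metric $g_E$ with $g_E-g'\to0$ in $C^{2,\alpha}\cap W^{2,2}$. For large~$R$ we thus have $\|g-g_E\|_{C^2}\lesssim\delta$ and $\|g-g_E\|^2_{W^{2,2}}\lesssim\delta^2V$. Einstein metrics are critical points of $\int|\scal|^{n/2}$, which gives the last assertion.
\end{proof}

From now on $M$ carries the metric~$g$. We write $X$ for its universal covering and $\Gamma=\pi_1M$, and we also use $B$ and~$N$ for their preimages in~$X$.

\section{Measure cycles of ideal simplices}\label{cycles}

In this section, we evaluate a volume cocycle on measure cycles and determine its values on almost regular simplices.

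\subsection{A volume cocycle}

For $y\in X$ and $\xi\in X\cup\partial X$, let $u_\xi(y)\in T_yX$ be the vector of length $\tanh d(y,\xi)$ pointing to~$\xi$. Fix a smooth, non-negative, rotation invariant $n$-form of integral one, supported in the ball of radius $1/(2n)$ in~$\R^n$. Let $\omega(u_0,\dots,u_n)$ be its integral over the affine simplex with these vertices; this is a smoothed version of Sullivan's cocycle~\cite{sullivan}. For $S=(\xi_0,\dots,\xi_n)$ we put
\[ \omega_S(y)=\omega\bigl(u_{\xi_0}(y),\dots,u_{\xi_n}(y)\bigr),\qquad c(S)=\int_X\omega_S\,f .\]
In $\HH^n$, the Klein model and Fubini's theorem show that $c$ is the signed volume of the straight simplex.

Triangles in~$X$ are thin. So $\omega_S$ is supported within bounded distance of the edges of~$S$. At a point of the support at distance~$s$ from all finite vertices and all centres of triangles of~$S$, the $u_{\xi_i}$ form two clusters of diameter $\lesssim e^{-(1-C\delta)s}$. Since $\omega$ is $\det(u_1-u_0,\dots,u_n-u_0)$ times a smooth function and $n-1\ge5$, we get
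\begin{equation}\label{decay}
 |\omega_S(y)|\lesssim e^{-4.9s},\qquad \int_X|\omega_S|\lesssim1 .
\end{equation}

Let $z$ be a real singular fundamental cycle of~$M$. Replace each vertex of each lifted simplex by its visual probability measure on~$\partial X$, take products, and alternate. This gives an alternating signed measure~$\zeta$ on the $\Gamma$-orbits of $(n+1)$-tuples of distinct ideal points. We have $\|\zeta\|\le\|z\|_1$, and the push-forward of~$\zeta$ under each face map is zero. We write $\zeta=\sigma\mu$ with $\mu=|\zeta|$ and $\sigma=\pm1$, and use the same letters for the invariant lifts. Then
\begin{equation}\label{degree}
 \int\omega_S(y)\,d\zeta(S)=1\ \text{ for almost all }y\in X,\qquad\text{hence}\qquad\int c\,d\zeta=\int_Mf,
\end{equation}
where the second integral against~$\zeta$ is taken modulo~$\Gamma$. Indeed, the first identity holds for the lift of~$z$, because $\xi\mapsto u_\xi(y)$ is a homeomorphism from~$X$ onto the open unit ball. The prism homotopy carries it over to~$\zeta$, and all sums converge absolutely by~\eqref{decay}.

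The positive and negative parts of~$\zeta$ have the same $i$-th face marginal. Thus there is a symmetric measure $\pi_i$ on pairs $(S,S')$, with both marginals equal to~$\mu$, such that $S$ and~$S'$ have the same $i$-th face and opposite signs.

\subsection{Almost regular simplices}

The \emph{centre} of an ideal tuple~$S$ is the point $x$ with $\sum_i u_{\xi_i}(x)=0$, and its \emph{legs} are the rays $[x,\xi_i)$. Let $\dev S$ be the Euclidean norm of the difference between the Gram matrix of the $u_{\xi_i}(x)$ and that of a regular simplex. Let $\vol S$ be the volume of the ideal simplex of~$\HH^n$ determined by these unit vectors.

\begin{lemma}\label{gap}
There is $\varepsilon_0>0$ with the following properties.
\begin{enumerate}
\item If $\dev S\le\varepsilon_0$, then $v_n-\vol S\gtrsim(\dev S)^2$.
\item If $\dev S>\varepsilon_0$, or if $\sigma(S)$ is not the orientation of $(u_{\xi_i}(x))_i$, then $v_n-\sigma c(S)\gtrsim1$.
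\end{enumerate}
\end{lemma}

\begin{proof}
(1) The difference $E$ of the Gram matrices has zero diagonal and zero row sums. Such matrices form an irreducible representation of the symmetric group, of dimension $(n+1)(n-2)/2$. Put $E'=\frac n{n+1}E$ and $P(t)=\sum_{i\ne j}t_it_j$. In the Klein model, $\vol S$ is a constant multiple of
\[ \det(1+E')^{1/2}\int_{\Delta^n}\bigl(P(t)-t^TE't\bigr)^{-(n+1)/2}\,dt. \]
The linear term vanishes by symmetry. The ratio $t^TE't/P(t)$ is a convex combination of off-diagonal entries of~$E'$, so the average of its square over all permutations of~$t$ is at most $|E'|^2/(n(n+1))$. Hence the quadratic term of $\vol S/v_n$ is at most $\bigl(\frac{n+3}{8n}-\frac14\bigr)|E'|^2$, and this coefficient is negative.

(2) Consider a sequence of such tuples with $\delta\to0$. Suppose there are points from which all vertices are seen under angles bounded below. Then a subsequence converges to an ideal simplex of~$\HH^n$, and $c$ converges to its signed volume by~\eqref{decay}. Only regular simplices have volume~$v_n$~\cite{hm}. If there are no such points, $\omega_S\to0$ uniformly along a subsequence, and $c\to0$ by~\eqref{decay}.
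\end{proof}

\begin{defi}
A tuple is \emph{bad} if it is as in Lemma~\ref{gap}(2), and \emph{good} otherwise. For good~$S$, let $\lambda(S)=e^{-t}$, where $t\in[0,\infty]$ is the distance from the centre to the set of points of~$N$ lying within~$r_1$ of the legs. Here $r_1$ is a sufficiently large constant. We put
\[ \cost S=\begin{cases}(\dev S)^2+\delta^2\lambda(S)^2&\text{if $S$ is good,}\\ 1&\text{if $S$ is bad,}\end{cases}\qquad D=\int\cost d\mu .\]
\end{defi}

Fix a regular tuple of unit vectors in~$\R^n$. For good~$S$, let $[S]$ be the orthonormal frame at the centre in which the $u_{\xi_i}$ are closest to this tuple. Let $\nu$ be the image of the good part of~$\mu$ on the bundle $FM$ of all orthonormal frames. We regard $\cR$ as a tensor valued function on~$FM$.

\subsection{The first variation}

A \emph{path} $h$ is a composition of three rotations and two frame flows. It defines a volume preserving diffeomorphism $T_h$ of~$FM$. If $|h|$ is its total flow time and $\rho_h=e^{(1+C\delta)|h|}$, the $j$-th derivatives of~$T_h$ are $O_j(\rho_h^j)$.

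\begin{prop}\label{expansion}
There is a function $\varphi=\int\langle\cR\circ T_h,d\vartheta(h)\rangle$ on~$FM$, where $\vartheta$ is a tensor valued measure on paths, such that
\begin{enumerate}
\item $\int\rho_h\,d|\vartheta|\lesssim1$ and $\int\rho_h^2\,d|\vartheta|\lesssim\log(1/\delta)$;
\item $\int d\vartheta$ pairs to $O(\delta^2)$ with the tensor of constant curvature one;
\item for all good~$S$,
\[ \sigma c(S)=\vol S+\varphi[S]+O\bigl(\delta\dev^2+\delta\lambda\dev+\delta^2\lambda^2+\delta\min(\lambda,\delta)^2\bigr).\]
\end{enumerate}
\end{prop}

\begin{proof}
For a unit vector~$u$, let $A$ be the Hessian of its Busemann function minus the projection onto~$u^\perp$. Then $Au=0$, and the Riccati equation along the ray~$\gamma$ of~$u$ gives
\begin{equation}\label{riccati}
 A=-\int_0^\infty e^{-2t}\bigl(\cR(\cdot,\dot\gamma)\dot\gamma+A^2\bigr)\,dt .
\end{equation}
If $\gamma$ first meets~$N$ at time~$t_0$, it follows that $|A|\lesssim\delta e^{-2t_0}$ and that the Lipschitz constant of~$A$ at~$u$ is $\lesssim\delta e^{-t_0}$.

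Use polar coordinates $y=\exp_x(sw)$ about the centre of~$S$. In a parallel frame, the vectors $u_i=u_{\xi_i}(y)$ satisfy
\[ \partial_su_i=-(w-\langle w,u_i\rangle u_i)-Aw. \]
Let $u_i^0$ be the solutions for $A=0$; they compute $\vol S$. A small cap about~$-w$ is forward invariant, so only directions~$w$ within $O(e^{-s})$ of some leg contribute to~$c(S)$. For such~$w$, the other $n$ vectors $u^0_j$ lie within $O(e^{-s})$ of~$-w$. Thus the $j$-th derivatives of~$\omega$ are $O(e^{-(n-1-j)s})$ within distance $e^{-s}$ of~$u^0$. All rays that occur stay within bounded distance of the legs until they meet~$N$. If $r_1$ is large enough, we therefore have $|A|\lesssim\delta a$, where $a=\min(1,\lambda e^s)^2$.

Use stereographic coordinates centred at~$w$ for the vector belonging to the nearby leg, and centred at~$-w$ for the others. The equations become $z'=z+F$ and $z'=-z+F$. Here $F$ is $O(\delta)$-Lipschitz, $|F|\lesssim\delta a$, and in the first case $|F|\lesssim\delta a|z|$ because $Au=0$. By variation of constants, $|u-u^0|\lesssim\delta ae^{s/20}$, and $u-u^0$ differs by $O(\delta^2ae^{s/10})$ from the solution of the linearised equation.

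Define $s_*$ by $e^{-s_*}=(\delta\lambda)^{0.45}$. For $s\le s_*$ we have $|u-u^0|\ll e^{-s}$, so we can expand~$\omega$. The volume density and~$f$ have expansions in~$\cR$ with the same error bounds. By~\eqref{decay}, the range $s\ge s_*$ contributes $O(\delta^2\lambda^2)$; the same holds for the linear terms. This gives
\[ \sigma c(S)=\vol S+L+O(\delta^2\lambda^2), \]
where $L$ is linear in the values of $A$ and~$\cR$ along~$u^0$. The values at radius~$s$ have total weight $\lesssim e^{-3.9s}$.

Now move the initial vectors $u_i(x)$ to the regular tuple of~$[S]$. The arguments of~$A$ move by $O(e^s\dev)$, and the weights change by $O(e^{-2.9s}\dev)$. On the way, $|A|\lesssim\delta(\lambda+\dev)^2e^{2s}$, and $A$ has Lipschitz constant $\lesssim\delta(\lambda+\dev)e^s$. So $L$ changes by $O(\delta(\lambda+\dev)\dev)$. Finally, drop $A^2$ from~\eqref{riccati} and stop the integral at $t=\log(1/\delta)$. The resulting function is~$\varphi$. This last change is within the error term of~(3), and the weights $e^{-3.9s-2t}$ give~(1).

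The same expansion, with $\lambda=1$, applies to a space of constant curvature close to~$-1$. There the factor~$f$ compensates the scaling, so $|c|=v_n$ on regular tuples. Hence the untruncated linear term vanishes on constant curvature tensors, which gives~(2).
\end{proof}

For $s\le s_*$, the hyperbolic determinant $\det(u^0_j-u^0_0)$ has constant sign and size comparable to $e^{-(n-1)s}$, so the perturbation does not change its sign. Together with~\eqref{decay}, this shows that for all tuples
\begin{equation}\label{negative}
 \int_X(\sigma\omega_S)_-\ \lesssim\ \cost S .
\end{equation}

\section{Equidistribution}\label{equi}

We now show that $\nu$ is so close to being locally uniform that $\varphi$ makes no contribution of first order.

\subsection{Local estimates}

Identify $G=\Isom(\HH^n)$ with the ordered regular ideal simplices, and give it a right invariant metric. Reflection in the $i$-th face is right multiplication by an element~$r_i$. The dihedral angle $\arccos\frac1{n-1}$ is an irrational multiple of~$\pi$, and the rotations about the faces of codimension two span the Lie algebra. So the $r_i$ generate a dense subgroup. In the basis of face normals its matrices are rational.

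For dense subgroups with algebraic entries of a connected simple Lie group, \cite[Corollary~H]{bisg} states that on a bounded set with non-empty interior, the delayed random walk defined by some finite subset has a spectral gap. Let $\Omega\subset G$ be the set of frames over a ball of radius~$5$. Passing between the two components by a reflection, we get finitely many words $w$ in the~$r_i$ such that, for $p=2$ and every function~$F$ with median~$m$ on~$\Omega$,
\begin{equation}\label{poincare}
 \int_\Omega|F-m|^p\lesssim\sum_w\int_{\Omega\cap\Omega w^{-1}}|F(g)-F(gw)|^p\,dg .
\end{equation}
Applying this to $(F-m)|F-m|$ and using the Cauchy--Schwarz inequality gives~\eqref{poincare} for $p=4$.

Fix a radius~$r$ that is large compared with these words; we may assume $r_1\gg r$. A tuple is \emph{located} at $y\in X$ if three of its vertices are seen from~$y$ under pairwise angles at least~$1$. For $o\in X$, let $\mu_o$ be the restriction of~$\mu$ to the tuples located somewhere in $B(o,r)$. Put
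\[ \epsilon_o^2=\int\cost d\mu_o,\qquad M_o=\nu\bigl(\text{frames over }B(o,r)\bigr). \]
Each tuple is counted for a set of points~$o$ of bounded volume, so $\int_M\epsilon_o^2\,do\lesssim D$. A good tuple has $\sigma\omega_S=1$ near its centre. Integrating~\eqref{degree} over $B(o,r+1)$ and using~\eqref{negative}, we find
\begin{equation}\label{density}
 \int_M(M_o-C)_+\,do\lesssim D .
\end{equation}

Normal coordinates at~$o$ identify the frames over $B(o,r)$ with a subset of~$G$. This chart is isometric unless $B(o,r)$ meets~$N$. In that case its distortion is $O(\delta)$, and the good tuples centred in it have $\lambda\gtrsim1$. Let $(S,S')$ be a $\pi_i$-pair of good tuples in the chart. By the proof of Proposition~\ref{expansion}, their visual vectors agree with hyperbolic ones up to $O(\delta\lambda)$ at bounded distance from the centres. The tuples share a face and have opposite orientations. Hence
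\begin{equation}\label{reflect}
 d\bigl([S]r_i,[S']\bigr)^2\lesssim\cost S+\cost S' .
\end{equation}

For $\rho\ge1$, a \emph{kernel of scale $1/\rho$} is a function $\rho^{\dim G}\eta^4$ on~$G$, where $\eta\ge0$ is $O(\rho)$-Lipschitz and supported within $2/\rho$ of the identity.

\begin{lemma}\label{smoothing}
Let $\kappa$ be such a kernel, let $\beta(g)=\int\kappa(gg'^{-1})\,d\nu(g')$ in the chart at~$o$, and let $m$ be the median of~$\beta$ on~$\Omega$. Then $m\lesssim M_o$, and for $p\in\{2,4\}$,
\[ \int_\Omega|\beta^{1/p}-m^{1/p}|^p\lesssim\int\min(1,\rho^2\cost)^{p/2}\,d\mu_o .\]
\end{lemma}

\begin{proof}
The numbers $\beta(g)^{1/p}$ and $\beta(gr_i)^{1/p}$ are the $L^p(\pi_i)$-norms of $\kappa^{1/p}(g[S]^{-1})$ and $\kappa^{1/p}(gr_i[S']^{-1})$, where both functions are set to zero on bad tuples. By Minkowski's inequality and~\eqref{reflect}, the integral of $|\beta(g)^{1/p}-\beta(gr_i)^{1/p}|^p$ over the frames above $B(o,r/2)$ is bounded by the right hand side. Now apply~\eqref{poincare}, treating each word letter by letter.
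\end{proof}

\subsection{Thin sets}

\begin{lemma}\label{thin}
Integrating over good tuples, we have
\[ \int\lambda^2\,d\mu\lesssim V+D,\qquad\int\min(\lambda,\delta)^2\,d\mu\lesssim\delta V+D .\]
\end{lemma}

\begin{proof}
If $\lambda(S)\ge1/\rho\ge\dev S$, every frame within $O(1/\rho)$ of~$[S]$ has a leg that comes within bounded distance of~$B$ before time $\log\rho+C$. The frame flow preserves volume, so these frames form a set of volume $\lesssim V(1+\log\rho)$. Integrate the inequality $\beta\lesssim m+|\beta^{1/4}-m^{1/4}|^4$ over this set in each chart, and then over~$o$. Lemma~\ref{smoothing} with $p=4$ and~\eqref{density} give
\[ \mu\{\lambda\ge1/\rho\}\lesssim V(1+\log\rho)+D+\int\min(1,\rho^2\cost)^2\,d\mu ; \]
the last term also accounts for the tuples with $\dev>1/\rho$. Multiply by $\rho^{-2}$ and sum over all dyadic $\rho\ge1$, respectively $\rho\ge1/\delta$. Since $\sum_\rho\rho^{-2}\min(1,\rho^2t)^2\lesssim t$, the claims follow.
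\end{proof}

\subsection{The lower bound}

\begin{lemma}\label{mean}
We have $\bigl|\int\varphi\,d\nu\bigr|\lesssim\delta\sqrt{VD}+\delta\log(1/\delta)D+\delta^2V$.
\end{lemma}

\begin{proof}
Let $\chi_o\ge0$ be smooth bump functions on $B(o,1)$, chosen equivariantly and with $\int\chi_o\,do=1$. Put $m(o)=\int\chi_o\,d\nu/\int\chi_o$, where both integrals are over frames. Let $F$ be supported over $B(o,4)$, with $|\nabla^jF|\lesssim_j\rho^j$ for all~$j$. We claim that
\begin{equation}\label{test}
 \Bigl|\int F\,d\nu-m(o)\int F\Bigr|\lesssim\rho\,\epsilon_o\bigl(M_o\vol\operatorname{supp}F\bigr)^{1/2}+\rho^2\epsilon_o^2+\delta M_o\mathbf 1_{d(o,N)\le r}.
\end{equation}
The last term pays for the distortion of the chart, so we may work in~$G$. Cut off a local fundamental solution of a high power $(\rho^{-2}\Delta)^l$ of the rescaled Laplacian at distance~$1/\rho$. This writes $F$ as a sum of convolutions of $F$ and of $(\rho^{-2}\Delta)^lF$ with Lipschitz functions, each of which is a difference of two kernels of scale~$1/\rho$. Apply Lemma~\ref{smoothing} with $p=2$ to these kernels, using
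\[ |\beta-m|\le2\sqrt m\,|\sqrt\beta-\sqrt m|+|\sqrt\beta-\sqrt m|^2\qquad\text{and}\qquad\int\Delta^lF=0 .\]
This proves~\eqref{test} with some constant independent of~$F$ in place of~$m(o)$. The case $F=\chi_o$ allows us to replace that constant by~$m(o)$.

Fix a path~$h$. The support of $\cR\circ T_h$ has volume $\lesssim V$. Apply~\eqref{test} to the components of $\chi_o\,\delta^{-1}\cR\circ T_h$ with $\rho=\rho_h$, and integrate over~$o$. With $\bar m=\int\chi_o\,m(o)\,do$, the Cauchy--Schwarz inequality and~\eqref{density} give
\[ \int\cR\circ T_h\,d\nu=\int_{FM}(\cR\circ T_h)\,\bar m+O\bigl(\delta\rho_h\sqrt{VD}+\delta\rho_h^2D+\delta^2\rho_hV\bigr).\]
The case $\rho=1$ of~\eqref{test} bounds $|m(o)-m(o')|$ for $d(o,o')\le3$. Follow the path in unit steps and use the invariance of volume. This shows that we may replace $\bar m$ by $\bar m\circ T_h$ within the same error, so the main term becomes $\int_{FM}\cR\,\bar m$. As $\bar m$ depends only on the base point, this tensor is $O(n)$-invariant. It is therefore a constant curvature tensor, of size $\lesssim\delta(V+D)$. Now integrate against~$\vartheta$ and use Proposition~\ref{expansion}(1) and~(2).
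\end{proof}

\begin{theorem}\label{lower}
We have $v_n\|\zeta\|\ge\vol(M,g_E)+D/C-C\delta^2V$.
\end{theorem}

\begin{proof}
By~\eqref{degree}, $v_n\|\zeta\|-\int f=\int(v_n-\sigma c)\,d\mu$. Insert Lemma~\ref{gap} and Proposition~\ref{expansion}(3). By Lemma~\ref{thin},
\[ \mu(\mathrm{bad})+\int_{\mathrm{good}}\dev^2d\mu\ \ge\ D/2-C\delta^2V .\]
By Lemmas \ref{thin} and~\ref{mean}, the integrals of~$\varphi$ and of the error terms are $O(\delta\sqrt{VD}+\delta\log(1/\delta)D+\delta^2V)$. For small~$\delta$ they can be absorbed. Lemma~\ref{einstein} completes the proof.
\end{proof}

\section{Proving the strict inequality}\label{proofsec}

We first state the Euclidean obstruction. Then we prove Theorem~\ref{excess} in two steps: we choose a suitable point of~$B$, and we linearise the cycle around it.

\subsection{Tests for Euclidean cycles}

Let $d=n-1\ge5$. For an ordered simplex $\tau=(x_0,\dots,x_d)$ in~$\R^d$, let $E(\tau)$ be the vector $(\log|x_i-x_j|^2)_{i<j}$ modulo constant vectors. It vanishes exactly on regular simplices. We parametrise these by their centre~$x$, their frame $k\in O(d)$ and their edge length~$\ell$, and put $d\tau=dx\,dk\,d\ell/\ell$.

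\begin{defi}
A \emph{field} is a function on regular simplices with values in $\R^{\mathrm{edges}}/\mathrm{constants}$ that is equivariant under permutations of the vertices. A symmetric $2$-tensor $\gamma$ on~$\R^d$ defines the field $E^\gamma$ whose entries are the values of $\gamma(x)$ on the unit edge vectors.

A \emph{test} is a function $\Xi(\tau)=\operatorname{or}(\tau)\sum_i\psi_i(\text{$i$-th face of }\tau)$ that vanishes on all regular simplices. Here $\operatorname{or}$ is the orientation, and the $\psi_i$ are smooth and compactly supported near the regular faces. The derivative $d\Xi$ along the regular simplices is a linear form in~$E$.
\end{defi}

Put $a=e_1+ie_3$ and $b=e_2+ie_4$, and
\[ P\gamma=\partial_a^2\gamma(b,b)-2\partial_a\partial_b\gamma(a,b)+\partial_b^2\gamma(a,a). \]
This is a component of the linearised Weyl tensor. It annihilates scalar tensors and Lie derivatives of the Euclidean metric.

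\begin{theorem}\label{euclid}
For each $\psi\in C_c^\infty(\R^d)$ there are a ball $K_\psi$ and complex valued tests $\Xi_t$, $0<t\le1$, with the following properties. The derivatives $d\Xi_t$ are bounded uniformly in~$t$ and supported in $\{x\in K_\psi,\ t\le\ell\le2t\}$. For every bounded measurable~$\gamma$,
\[ \lim_{t\to0}\int d\Xi_t(E^\gamma)\,d\tau=\langle\partial_a^{18}P\gamma,\psi\rangle .\]
\end{theorem}

The proof is given in the Appendix. We apply the theorem to the following tensor. Let $\Sigma\subset\R^d$ be a round sphere of codimension two, let $\theta$ be the angle function of the pencil of spheres through~$\Sigma$, and let
\begin{equation}\label{gamma}
 \gamma=2\,d\theta^2/|d\theta|^2 .
\end{equation}
Away from~$\Sigma$, and up to a scalar tensor, $\gamma$ is locally the Lie derivative of the metric along $\theta\,\partial_\theta$, where $\partial_\theta$ is the conformal rotation field. So $P\gamma$ is supported on~$\Sigma$. Choose coordinates in which $e_1,e_2$ are normal to~$\Sigma$ at some point, and blow up at that point. In the limit, $P\gamma$ is $2\operatorname{div}(x/|x|^2)=4\pi\delta_0$ in the $(x_1,x_2)$-plane. Thus $P\gamma$ is non-zero and has compact support, and the Fourier transform shows that
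\begin{equation}\label{signal}
 \partial_a^{18}P\gamma\ne0 .
\end{equation}

\subsection{First step -- choosing a base point}

Assume that Theorem~\ref{excess} fails for some~$K$. Then there is a sequence of manifolds with $\delta\to0$, and of fundamental cycles, such that $v_n\|\zeta\|\le\vol(M,g_E)+K\delta^2V$. From now on constants may depend on~$K$. Theorem~\ref{lower} gives
\[ D\lesssim\delta^2V. \]

Integrate~\eqref{degree} over the tube~$N$. A good tuple whose centre is at distance at least $r_0$ from~$B$ contributes $\lesssim\lambda^4\lesssim e^{-2r_0}\lambda^2$. By Lemma~\ref{thin}, we can fix $r_0$ so that the good tuples centred within~$r_0$ of~$B$ have mass $\gtrsim V$. In view of~\eqref{density}, there is a set of points $o\in B$ of volume $\gtrsim V$ such that
\begin{enumerate}
\item[(i)] the $\nu$-mass over $B(o,r_0+1)$ lies between $1/C$ and~$C$.
\end{enumerate}

Let $H\subset\HH^n$ be a subspace of codimension two. A frame at~$o$ adapted to~$B$, chosen measurably in~$o$, identifies $B(o,R)\subset X$ with a ball in~$\HH^n$ carrying the metric~\eqref{model}. The geodesics through~$o$ are hyperbolic geodesics. For $\xi\in\partial X$, let $\hat\xi\in\partial\HH^n$ be the point seen from~$o$ in the same direction. Fix a small open ball $U\subset\partial\HH^n$ whose closure misses~$\partial H$. The points of a component of $B\subset X$ from which a given~$\xi$ is seen at a definite angle to~$B$ form a set of bounded diameter. By Chebyshev's inequality, we can thus choose $o$ satisfying~(i) and also
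\begin{enumerate}
\item[(ii)] for each integer $j\le R/2$, the tuples located in $B(o,j)$ have total cost at most $C_j\delta^2$;
\item[(iii)] the good tuples centred in $B(o,R/2)$ with $\hat\xi_0\in U$ have total cost at most $C\delta^2$.
\end{enumerate}

\subsection{Second step -- linearising the cycle}

Choose isometries of~$\HH^n$, depending smoothly on $\xi\in U$, that send $\xi$ to~$\infty$ in the half-space model. Then a tuple with $\hat\xi_0\in U$ becomes a pair $(\xi,\tau)$, where $\tau$ is a simplex in~$\R^d$. On regular tuples, Haar measure is $d\xi\,d\tau$ for a smooth positive measure~$d\xi$. Let $\gamma_\xi$ be the tensor~\eqref{gamma} associated with the image of~$\partial H$.

\begin{lemma}\label{chart}
Consider good tuples $S=(\xi,\tau)$ centred in a fixed ball about~$o$, and let $\delta\to0$. With constants independent of the ball,
\[ |E(\tau)|\lesssim\dev S+\delta,\qquad|E(\tau)+\delta E^{\gamma_\xi}|\lesssim\dev S+\delta\,\eta(\xi,\tau)+o(\delta). \]
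Here $E^{\gamma_\xi}$ is evaluated at a nearest regular simplex, and $\eta$ is a fixed bounded function that tends to zero with the edge length, locally uniformly for centres outside~$\partial H$.
\end{lemma}

\begin{proof}
Since $R\ge1/\delta$, we may compute directions in the model~\eqref{model}, with an error $o(\delta)$. Its geodesics have hyperbolic geodesic curvature $O(\delta)$. So the direction towards an ideal point differs from the hyperbolic direction by $O(\delta)$, which gives the first estimate.

Let $\tau$ be small compared with its distance to~$\partial H$, and let $\theta_0$ be the angle of the centre~$y$ of~$S$. On a Euclidean half-ball around~$\tau$ of definite size, the map $\Theta\colon\theta\mapsto\theta_0+(1+\delta)(\theta-\theta_0)$ is an isometry from~\eqref{model} to the hyperbolic metric. It fixes~$y$ and moves the points of the vertical ray above~$y$ by a hyperbolic distance $O(\delta)$. Hence it maps the ray from $y$ to~$\infty$ in~\eqref{model} to a hyperbolic geodesic whose direction at~$y$ is vertical up to $O(\delta\ell)$, where $\ell$ is the edge length. Therefore $|E(\Theta\tau)|\lesssim\dev S+\delta\eta+o(\delta)$. On the other hand, $E(\Theta\tau)=E(\tau)+\delta E^{\gamma_\xi}+O(\delta\eta+\delta\dev S)+o(\delta)$.
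\end{proof}

\begin{proof}[Proof of Theorem~\ref{excess}]
Push the good part of~$\mu$ forward by $\xi\mapsto\hat\xi$, and pass to a subsequence. By (i), (ii) and~\eqref{reflect}, these measures converge weakly to a non-zero Radon measure on the regular tuples that is invariant under all~$r_i$. Since the $r_i$ generate a dense subgroup, the limit is $m$ times Haar measure, with $m>0$.

Multiply the measures by $\dev S/\delta$ and, where $\hat\xi_0\in U$, by $E(\tau)/\delta$. By (ii) and Lemma~\ref{chart}, we may assume that they converge to $m\Delta\,d\xi\,d\tau$ and $mE_\xi\,d\xi\,d\tau$. The densities are locally square integrable, and $E_\xi$ is a field because $\mu$ is symmetric. Moreover,
\begin{equation}\label{limit}
 \int_U\int\Delta^2\,d\tau\,d\xi<\infty,\qquad|E_\xi+E^{\gamma_\xi}|\lesssim\Delta+\eta ,
\end{equation}
by (iii) and Lemma~\ref{chart} respectively.

Let $\Xi$ be a test and $\alpha\in C_c^\infty(U)$. The face marginals of~$\zeta$ vanish, so $\alpha(\xi)\operatorname{or}(\tau)\Xi(\tau)$ has integral zero against~$\zeta$. On good tuples, $\sigma$ equals $\operatorname{or}(\tau)$ up to a global sign. By~(ii), the bad tuples and the quadratic Taylor remainder of~$\Xi$ contribute $O(\delta^2)$. Dividing by~$\delta$ and passing to the limit, we obtain
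\[ \int\alpha(\xi)\,d\Xi(E_\xi)\,d\tau\,d\xi=0 .\]

By~\eqref{signal}, we can choose $\psi$ and~$\alpha$ with $\int\alpha(\xi)\langle\partial_a^{18}P\gamma_\xi,\psi\rangle\,d\xi\ne0$. Apply the last identity to the tests $\Xi_t$ of Theorem~\ref{euclid}, with $t=2^{-j}$. Let $Z_j=U\times\{x\in K_\psi,\ 2^{-j}\le\ell\le2^{1-j}\}$. The second part of~\eqref{limit} shows that $\int_{Z_j}(\Delta+\eta)$ is bounded away from zero for large~$j$, whereas $\int_{Z_j}\eta\to0$. The sets $Z_j$ have disjoint interiors and all have the same finite measure. Hence $\int\Delta^2=\infty$, which contradicts~\eqref{limit}.
\end{proof}

\section{Applications}\label{apps}

A single example rules out the hyperbolic constant in several inequalities.

\begin{cor}
Let $n\ge6$ and $\varepsilon>0$. Each of the following statements is false, even for Einstein metrics with $|\sec+1|<\varepsilon$:
\begin{enumerate}
\item $\Ric\ge-(n-1)g$ implies $v_n\|M\|\le\vol M$;
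\item $\scal\ge-n(n-1)$ implies $v_n\|M\|\le\vol M$;
\item $(n(n-1))^{n/2}v_n\|M\|\le\int_M|\scal|^{n/2}$;
\item $(n-1)^nv_n\|M\|\le h^n\vol M$, where $h$ is the volume entropy.
\end{enumerate}
\end{cor}

\begin{proof}
Use the manifolds of Theorem~\ref{main}. For~(4), Bishop's inequality gives $h\le n-1$.
\end{proof}

In particular, the optimal constants in Gromov's main inequality and in the integral inequality of~\cite{openai} are not the hyperbolic ones when $n\ge6$.

\appendix
\section{The Euclidean obstruction}

We prove Theorem~\ref{euclid}. By duality, it reduces to the non-existence of certain polynomial deformations of the Euclidean smearing cycle.

\subsection{Edge functions}

Identify $\mathbb G=\Isom(\R^d)$ with the ordered regular simplices of edge length one, and let $r_i$ reflect the $i$-th vertex in the opposite face. As in Section~\ref{equi}, the reflections fixing a given set of vertices generate a dense subgroup of its stabiliser. All functions are complex valued. A field on~$\mathbb G$ is \emph{compatible} if, for every~$i$, its restriction to the edges of the $i$-th face is $r_i$-invariant modulo constants. An \emph{edge function} is a symmetric function $e(x,y)$ on pairs at distance one; it defines the field $(e(x_i,x_j))_{i<j}$.

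\begin{lemma}\label{edge}
Every compatible polynomial field~$E$ comes from a polynomial edge function, which is unique up to a constant.
\end{lemma}

\begin{proof}
Let $Y$ be $\R^d$ with edges of length one, or $S^{d-1}$ with edges of length~$\pi/3$. We claim that a smooth antisymmetric function~$w$ on edges whose sum around each equilateral triangle is zero has the form $F(x)-F(y)$. The derivative of $w(\cdot,y)$ at~$x$, taken along the sphere about~$y$, defines an affine line in~$T_xY$ parallel to the edge. By the triangle relation, the lines of two edges of a triangle meet. So the lines of the edges of a regular simplex at~$x$ pass through one point. This point does not change when another vertex is reflected, and by density it depends only on~$x$. We obtain a $1$-form that is exact on all spheres of the given radius. It is therefore closed, hence equal to some~$dF$. The function $w(x,y)-F(x)+F(y)$ is constant, and it vanishes by antisymmetry.

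By compatibility and density, $E_{ij}-E_{il}$ depends only on $(x_i,x_j,x_l)$. The claim for the sphere about~$x_i$ writes it as $p(x_i,x_j)-p(x_i,x_l)$, where $p(x,\cdot)$ has mean zero. The claim for~$\R^d$ gives $p(x,y)-p(y,x)=F(x)-F(y)$. Put $e(x,y)=p(x,y)-F(x)$. Uniqueness is clear. It implies that $e$ spans a finite dimensional $\mathbb G$-module killed by high derivatives, so $e$ is a polynomial.
\end{proof}

For an edge function~$e$ put
\[ J_i(e)=\sum_{j\ne i}\langle\nabla_{x_i}e(x_i,x_j),\,x_j-c\rangle, \]
where $c$ now denotes the centre of the simplex. Changing the symmetric extension of~$e$ to other pairs of points changes all $J_i$ by the same function modulo $r_i$-invariant ones. We call $e$ a \emph{solution} if there is a polynomial~$\Phi$ on~$\mathbb G$, symmetric in the vertices, such that $\Phi-J_i(e)$ is $r_i$-invariant for all~$i$. Then $\Phi$ is unique up to a constant. Solutions form a $\mathbb G$-module. A \emph{flow} is a family $\beta_i\in C_c^\infty(\mathbb G)$ with $\beta_i\circ r_i=-\beta_i$ and $\sum\beta_i=0$.

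\begin{lemma}\label{flow}
If $e$ is a polynomial and $\sum_i\int\beta_iJ_i(e)=0$ for all flows, then $e$ is a solution.
\end{lemma}

\begin{proof}
The generators $Y_{ij}$ of the rotations about the faces of codimension two span the Lie algebra. So a function in $C_c^\infty(\mathbb G)$ of integral zero is the sum of an $r_0$-odd function and of terms $Y_{ij}\psi_{ij}$. The element $r_ir_j$ is the rotation by $\vartheta=2\arccos(1/d)$. The number $e^{\sqrt{-1}\vartheta}$ is algebraic and not a root of unity, so $|e^{\sqrt{-1}l\vartheta}-1|\gtrsim|l|^{-C}$ for $l\ne0$ by Baker's theorem~\cite{baker}. Fourier series along the circles therefore give $Y_{ij}\psi_{ij}=\chi-\chi\circ r_ir_j$ with $\chi\in C_c^\infty$.

Thus every function of integral zero is a sum $\sum\beta_i$ of $r_i$-odd functions that depend continuously on it. By hypothesis, $\sum\beta_i\mapsto\sum\int\beta_iJ_i$ defines a distribution~$\Phi$, unique up to a constant. It spans a finite dimensional module killed by high derivatives, so it is a polynomial. Average it over the permutations.
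\end{proof}

\subsection{Computations in null coordinates}

Map $\R^d$ to~$\C^2$ by $x\mapsto(a\cdot x,b\cdot x)$. The centred second moments of the image of a regular simplex vanish. Conversely, by Witt's theorem, each configuration of rank two with this property is the image of a complex regular simplex. Let $z$ be the image of one vertex and $x_1,\dots,x_d$ the images of the others. Move the origin to the mean of the~$x_j$, and put $s=1/(d+1)$. Then
\[ \sum x_j=0,\qquad\sum x_j\otimes x_j=-(1-s)\,z\otimes z,\qquad c=sz, \]
and the reflection is $z\mapsto-z$. Let $e(z,x)$ be a symmetric polynomial on $\C^2\times\C^2$, and let $e_r$ be its part of degree~$r$ in~$z$. The odd part of $J(e)+s\sum_{\mathrm{edges}}e$ is
\begin{equation}\label{mismatch}
 \cM(e)=\sum_{r\text{ odd}}\ \sum_j\bigl((x\cdot\partial_z)e_{r+1}+s(1-r)e_r\bigr)(z,x_j).
\end{equation}
So $e$ is a solution if and only if $\cM(e)$ is the odd part of a symmetric polynomial~$\Phi$.

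We label irreducible representations of $O(d)$ by partitions, with $a,b$ as the first two weight vectors. By the Peter--Weyl theorem, a translation invariant highest weight vector of type $(l_1,l_2)$ is a polynomial of bidegree $(l_1,l_2)$ in the centred null coordinates. If it is symmetric, it is a polynomial in the centred power sums $p_{ij}$ with $i+j\ge3$. We write $w=z-x$ and $m=(z+x)/2$. Subscripts on $m,w,z,x$ as arguments of~$e$ denote the two coordinates.

\begin{lemma}\label{onevar}
None of $w_1^8$, $w_1^{10}$, $m_1w_1^4$, $m_1w_1^6$ is a solution.
\end{lemma}

\begin{proof}
Only the first coordinate occurs, and we omit its index. Put $p_l=p_{l0}$ and $q_l=\sum x_j^l$. The variables $z,q_3,\dots,q_d$ are independent, and the symmetric translation invariant polynomials are freely generated by $p_3,\dots,p_{d+1}$. We have $p_l=q_l-lszq_{l-1}+O(z^2)$ and $q_2=O(z^2)$. So the terms linear in~$z$ of
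\[ p_3p_4,\ p_7;\qquad p_3p_5,\ p_8;\qquad p_3^2p_4,\ p_5^2,\ p_3p_7,\ p_{10}\]
are non-zero multiples of $q_3^2,q_6$; $q_3q_4,q_7$; $q_3^3,q_4q_5,q_3q_6,q_9$. Omit the monomials containing some $p_l$ with $l>d+1$. The only other monomials of these degrees are $p_4^2$ and $p_4p_6$. Hence taking the linear term is injective in degree~$7$, and has a kernel of dimension at most one in degrees $8$ and~$10$.

Let $l\in\{8,10\}$. Since $d\ge5$, none of $q_3,q_5,q_7,q_9$ vanishes identically at $z=0$. So the polynomials $\binom lrz^rq_{l-r}$, for odd $r\le l-3$, are independent. With respect to them, $\cM(w^l)$ and the odd parts of $-p_l$ and $-\sum_{\mathrm{edges}}w^l$ have the coefficients
\[ l-r+s(r-1),\qquad s^r,\qquad1 .\]
These three sequences are independent already for $r=1,3,5$. But the symmetric polynomials of degree~$l$ whose linear term is a multiple of $zq_{l-1}$ form a space of dimension at most two. Thus $w^l$ is not a solution.

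Let $l\in\{4,6\}$. By~\eqref{mismatch}, $w^l$ is a solution, with polynomial
\[ \Phi_0=-\tfrac3sp_4,\qquad\text{respectively}\qquad\Phi_0=-\tfrac5sp_6+\beta p_3^2,\quad\beta=\tfrac{10(3+5s)}{1+s}. \]
If $mw^l$ were a solution, its polynomial would be $c\Phi_0+\Phi_1$ with $\Phi_1$ translation invariant. Then $Z=\cM(mw^l)-sz\Phi_0^{\mathrm{even}}$ would be the odd part of~$\Phi_1$. For $l=4$,
\[ Z=5zq_4+(7-14s-2s^2+9s^3)z^5,\qquad p_5^{\mathrm{odd}}=-5szq_4+(1-5s+10s^2-6s^4)z^5 .\]
These are not proportional, because $sZ+p_5^{\mathrm{odd}}=(1-s)^2(1+s)(1+3s)z^5$. For $l=6$, modulo~$z^5$,
\begin{gather*}
 Z=14zq_6-s\beta zq_3^2+(75s^2+5s-10)z^3q_4,\\
 p_7^{\mathrm{odd}}=-7szq_6-35s^3z^3q_4,\qquad(p_3p_4)^{\mathrm{odd}}=-4szq_3^2+(1-s^2)z^3q_4 .
\end{gather*}
The linear terms force $\Phi_1=-\frac2sp_7+\frac\beta4p_3p_4$. This leaves the non-zero remainder $-\frac{35}2(1-s^2)z^3q_4$.
\end{proof}

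For a polynomial symmetric tensor $h$ on~$\C^2$, let $e_h(z,x)$ be the average of $h(w,w)$ over the segment from $x$ to~$z$. The \emph{curvature} of~$h$ is $\partial_1^2h_{22}-2\partial_1\partial_2h_{12}+\partial_2^2h_{11}$. The tensor $h_l=x_1^l(x_1dx_2-x_2dx_1)^2$ has curvature $(l+2)(l+3)x_1^l$, and
\[ e_{h_l}=\frac{(z\wedge x)^2}{l+1}\sum_{j=0}^lz_1^jx_1^{l-j} \]
is a highest weight vector of type $(l+2,2)$.

\begin{lemma}\label{twovar}
If the curvature of~$h$ is a polynomial in~$x_1$ of degree at most~$3$, then $e_h$ is a solution. The function $e_{h_4}$ is not a solution.
\end{lemma}

\begin{proof}
If the curvature vanishes, then $h$ is a symmetrised gradient, so $e_h=(z-x)\cdot(v(z)-v(x))$ for a polynomial covector field~$v$. For such functions, \eqref{mismatch} and the moment relations give $\cM=0$.

Let the curvature be any polynomial in~$x_1$. For $y\in\C^2$, let $e^y$ be the combination of the $e_{h_l}$, translated to~$y$, that has this curvature. Put $e=e^0$ and $Q_r=\sum_je_r(z,x_j)$. Terms of degree two in~$x$ do not contribute to~$Q_r$, because $\sum(z\wedge x_j)^2=0$. So~\eqref{mismatch} reads
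\[ \cM(e_h)=(1-s)\sum_{r\text{ odd}}(r-1)Q_r .\]
Consider the symmetric polynomial $\Psi=\sum_{\mathrm{edges}}e^c$. The difference $e^c-e^0$ has the form $(z-x)\cdot(v(z)-v(x))$. Its sum over all edges is therefore $d+1$ times its sum over the pairs $(c,\text{vertex})$. As $e^c(c,\cdot)=0$, the odd part of~$\Psi$ is $\sum_{r\text{ odd}}(1-s^{r-1})Q_r$. Hence
\[ \cM(e_h)-\tfrac2{1+s}\Psi^{\mathrm{odd}}=2(1-s)(1-s^2)Q_5+(\text{multiples of }Q_7,Q_9,\dots). \]
This is zero if the curvature has degree at most~$3$. For $h_4$ it is a non-zero multiple of the translation invariant function $Q=\sum_j(z\wedge x_j)^2z_1^3x_{j,1}$. It remains to show that $Q$ is not the odd part of a symmetric translation invariant highest weight vector of type~$(6,2)$. These are the polynomials
\[ \Phi=f_1(p_{30}p_{32}+p_{50}p_{12}-2p_{21}p_{41})+f_2(p_{40}p_{22}-p_{31}^2). \]

Take $z=(d+1,0)$ and $2u^2=-d(d+1)$. To first order in~$\epsilon$, let
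\[ x_{1}=\bigl(u-\tfrac\epsilon2,\ \beta+\tfrac{\epsilon\tau}{2u}\bigr),\qquad x_{2}=\bigl(-u-\tfrac\epsilon2,\ \beta-\tfrac{\epsilon\tau}{2u}\bigr),\qquad x_3=(\epsilon,\ \beta-\tau). \]
Choose $x_4,x_5$ on the second axis so that the moment relations hold, and let the remaining $x_j$ be zero. The even part of~$\Phi$ is even in~$\epsilon$. At $\epsilon=0$ we find $\partial_\epsilon Q=(d+1)^5\tau^2$ and
\begin{align*}
 \partial_\epsilon\Phi={}&u^2d(d+1)\Bigl(-3\beta^2\bigl((d-3)f_1-2f_2\bigr)+\beta\tau\bigl((2d-4)f_1-6f_2\bigr)\Bigr)\\
 &+\tau^2\bigl((3p_{30}+p_{50})f_1-2p_{40}f_2\bigr).
\end{align*}
The coefficients of $\beta^2$ and $\beta\tau$ must vanish. For $d>5$ this forces $f_1=f_2=0$. For $d=5$ it forces $f_1=f_2$, and then $(p_{30},p_{40},p_{50})=(210,900,1170)$ makes the coefficient of~$\tau^2$ vanish too. In both cases $\partial_\epsilon\Phi\ne\partial_\epsilon Q$.
\end{proof}

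\subsection{Polynomial solutions}

We now view edge functions on~$\R^d$ as functions of the midpoint~$m$ and the unit direction~$w$.

\begin{prop}\label{nosolution}
There is no solution of type $(20,2)$ and of degree~$20$ in~$m$ whose leading part is $h(m)(w,w)$ for a non-zero symmetric tensor~$h$.
\end{prop}

\begin{proof}
Otherwise there is such a solution of highest weight. After scaling, it is $e_{h_{18}}+e'$ with $e'$ of lower degree. By parity, $e'=\gamma^{18}+\gamma^{16}+\cdots$, where $\gamma^j$ is homogeneous of degree~$j$ in~$m$. Decompose $\gamma^j=\sum_l\gamma^j_l$ into spherical harmonics of even degree~$l$ in~$w$. Because of the type, $l\ge4$. By Lemma~\ref{twovar}, all derivatives of~$e'$ of order at least~$15$ are solutions, and so are their isotypic components.

The derivatives of order~$18$ are those of $\gamma^{18}$. Lemma~\ref{onevar} gives $\gamma^{18}_8=\gamma^{18}_{10}=0$. Next consider the components of type~$(7)$ of the derivatives of order~$17$. Since $\gamma_8^{18}=0$, they lie in the representation generated by $m_1w_1^6$, so they vanish. This says that the trace-free symmetrised gradient of $\gamma_6^{18}$ is zero, that is, $\gamma^{18}_6$ is a conformal Killing tensor of valence~$6$. Conformal Killing tensors of valence~$l$ on~$\R^d$ are polynomials of degree at most~$2l$~\cite{eastwood}. So $\gamma^{18}_6=0$. The components of type~$(5)$ then give $\gamma_4^{18}=0$ in the same way.

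Thus $\gamma^{18}$ only contains harmonics with $l\ge12$. It does not contribute to type~$(8)$ in the derivatives of order~$16$, nor to the types $(7)$ and~$(5)$ in those of order~$15$. The same argument therefore gives $\gamma^{16}_8=\gamma_6^{16}=\gamma^{16}_4=0$.

It follows that the derivatives of~$e'$ of order~$14$ have no component of type~$(6,2)$. On the other hand, one derivative of $e_{h_{18}}$ of order~$14$ is a non-zero multiple of~$e_{h_4}$ plus a solution of curvature zero. Projecting to type $(6,2)$ shows that $e_{h_4}$ is a solution. This contradicts Lemma~\ref{twovar}.
\end{proof}

\subsection{Construction of the tests}

\begin{proof}[Proof of Theorem~\ref{euclid}]
Choose a smooth retraction from almost regular faces to regular ones that commutes with similarities and permutations. For a simplex~$\tau$, let $\tau_i$ be the regular simplex with the retracted $i$-th face and the same orientation, and let $\ell_i$ be its edge length.

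Take a flow $(\beta_i)$. For each~$i$, take also two $r_i$-odd functions $\alpha_i,\alpha_i'\in C_c^\infty(\mathbb G)$ whose values are linear forms on the entries of~$E$ in the $i$-th face, modulo constants. For $\chi\in C_c^\infty(0,\infty)$, the function
\[ \Xi^\chi=\sum_i\chi(\ell_i)\bigl(\beta_i+\alpha_i(E)\bigr)+\ell_i\chi'(\ell_i)\,\alpha_i'(E) \]
is a test. Here the coefficients are evaluated at $\tau_i/\ell_i$, and each summand is cut off away from the regular faces. The derivative is
\[ d\Xi^\chi=\chi(\ell)A(\tau/\ell)+\ell\chi'(\ell)A'(\tau/\ell),\qquad A'=\sum_i(\beta_i\,d\log\ell_i+\alpha_i'), \]
where $A$ and $A'$ are compactly supported and independent of~$\chi$. Averaging the data over permutations of the vertices, we may take $A$ and $A'$ to be equivariant.

Suppose that polynomial fields $E,E'$ satisfy $\int A(E)+\int A'(E')=0$ for all these data. Varying $\alpha_i$ and $\alpha_i'$ shows that both are compatible. By Lemma~\ref{edge}, they come from edge functions $e$ and~$e'$. The variation of $\log\ell_i$ is then proportional to the mean of~$e'$ over the $i$-th face, which is $r_i$-invariant. So $\int A'(E')=0$.

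To compute $\int A(E)$, we may assume that $e$ is real. Take $\chi=1$ near~$1$, and integrate $\Xi^\chi$ against the measure
\[ \prod_{i<j}\delta_0\bigl(|x_i-x_j|^2-1-\epsilon e(x_i,x_j)\bigr)\,dx_0\cdots dx_d .\]
Up to a constant factor, the result is $\epsilon\int A(E)+O(\epsilon^2)$. Alternatively, integrate the $i$-th summand over~$x_i$ first. There are two solutions~$x_i$, of opposite orientations, each weighted by the reciprocal of a Jacobian. The gradient of the $j$-th barycentric coordinate is $2(x_j-c)$, so this Jacobian is a constant times
\[ 1+\epsilon\Bigl(J_i(e)+s\sum_{\mathrm{edges}}e\Bigr)+O(\epsilon^2). \]
As $\sum\beta_i=0$, we get $\int A(E)=-\sum\int\beta_iJ_i(e)$. By Lemma~\ref{flow}, $e$ is a solution.

Now consider the finite dimensional space of fields of type $(20,2)$ and of degree at most~$20$ in the centre. No function of the midpoint alone has this type. Hence, by Proposition~\ref{nosolution}, if $(E,E')$ in this space is annihilated by all data, the part of degree~$20$ of~$E$ is not a non-zero field of the form~$E^h$. So there is a linear form~$\Lambda$ on the parts of degree~$20$ that vanishes for all such~$E$ and satisfies
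\[ \Lambda(E^h)=\partial_a^{18}Ph(0). \]
Extend $\Lambda$ by zero to the other types. The displayed formula remains true, because its right hand side vanishes on them. By finite dimensional duality, there are data with $\int A(E)=\Lambda(E)$ and $\int A'(E')=0$ on our space. Project these data to the dual isotypic component. Then both identities hold for all polynomial fields of degree at most~$20$ in the centre.

In other words, for each frame the moments of~$A'$ of order at most~$20$ vanish, those of~$A$ of order less than~$20$ vanish, and those of~$A$ of order~$20$ represent~$\Lambda$. Choose $\chi_0\in C_c^\infty(1,2)$ with $\int\chi_0\,d\ell/\ell=1$. Put $\chi_t(\ell)=\ell^{-d-20}\chi_0(\ell/t)$ and
\[ \Xi_t(\tau)=\int_{\R^d}\psi(y)\,\Xi^{\chi_t}(\tau-y)\,dy .\]
Taylor expansion of~$\psi$ gives
\[ d\Xi_t(x,k,\ell)=\chi_0(\ell/t)\int\frac{(y\cdot\nabla)^{20}\psi(x)}{20!}\,A(y,k)\,dy+O(t), \]
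with support as required. The pairing of the main term with $E^\gamma$ is $\langle\partial_a^{18}P\gamma,\psi\rangle$.
\end{proof}

\end{document}
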